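\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\E{{\mathbb E}}
\def\cO{{\mathcal O}}
\def\cV{{\mathcal V}}
\def\cC{{\mathcal C}}
\def\cX{{\mathcal X}}
\def\cA{{\mathcal A}}
\def\cH{{\mathcal H}}
\def\cN{{\mathcal N}}
\def\cS{{\mathcal S}}
\def\Mb{\overline{{\mathcal M}}}
\def\fa{{\mathfrak a}}
\def\eps{\varepsilon}
\def\End{{\rm End}}

\begin{document}
\title{Teichm\"uller curves modulo primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An explicit integer $N$ is attached to the periods of an arbitrary Veech surface. The corresponding Teichm\"uller curve, together with its cusps and its family of differentials, is shown to have good reduction at every prime that does not divide $N$ and exceeds the multiplicities of the zeroes. In genus two this proves, for all odd primes, the rule for bad reduction found experimentally by Kumar and Mukamel. The points of the reduced curve where the differential becomes exact are then counted, and their number is expressed through a single Lyapunov exponent of the Teichm\"uller flow.
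\end{abstract}

\maketitle

\section{Introduction}

Teichm\"uller curves are the closed orbits of the $SL(2,\R)$ action on moduli spaces of holomorphic 1-differentials. They sit in these spaces in a very special way. Along such a curve the zeroes of the differential never collide, and the differential never vanishes on a component of a degenerate fiber. Korotkin and Zograf \cite{KZ} combined this property with their computation of the divisor of the tau function to interpret the formula of \cite{KoZ}, \cite{EKZ} for the sum of the Lyapunov exponents.

Teichm\"uller curves are defined over number fields \cite{Mc2}, so the same picture survives modulo all but finitely many primes. The problem is to say which primes. For a surface tiled by $s$ squares, the theory of tame covers gives good reduction at $p>s$ (cf.\ \cite{Fu}, \cite{Be}). Other Veech surfaces do not cover a torus, and the results known to us rely on explicit equations. Bouw and M\"oller \cite{BM2} studied in this way the Weierstrass curves $W_D$ in genus two for $D=13,17$. Kumar and Mukamel \cite{KM} computed $W_D$ for fundamental discriminants $D<100$, and observed in their examples that the bad primes divide
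\begin{equation}\label{ND}
D\prod_{e}\frac{D-e^2}{4}\,,\qquad e\equiv D \bmod 2,\quad e^2<D.
\end{equation}

Here we prove a general statement of this kind for every Teichm\"uller curve of 1-differentials, in any genus and with any trace field. Apart from small primes and the divisors of a discriminant, a bad prime must divide the norm of one of finitely many algebraic numbers, the possible areas of a piece of the surface. For square-tiled surfaces these numbers are $1,\dots,s$, and in genus two they give \eqref{ND}. At a good prime $p$ the differential is exact at precisely $(p\lambda-1)\chi/2$ points of the reduced curve. In this formula $-\chi$ is the Euler characteristic of the curve, and $\lambda$ is an individual Lyapunov exponent selected by the Frobenius element at $p$. Every exponent attached to a Galois conjugate of the tautological plane is obtained in this way. The method says nothing about the remaining exponents.

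The paper is organized as follows. In Section 2 we recall the Hodge theory of Teichm\"uller curves and define the integer $N$. Section 3 treats the reduction of a single differential. In Section 4 we pass to the whole curve and prove the good reduction theorem (Theorem 1). Section 5 is devoted to the formula for the Lyapunov exponents (Theorem 2).

\section{Teichm\"uller curves and their periods}

Let $(X,\omega)$ be a Veech surface of genus $g\geq2$ with zeroes $z_1,\dots,z_n$ of multiplicities $m_1,\dots,m_n$, and put $Z=\sum z_i$. Let $K$ be its trace field, $d=[K:\Q]$, and let $\sigma_0:K\to\R$ be the given embedding. Fix $\ell\geq3$. We denote by $V$ the normalization of a component of the Teichm\"uller curve in the moduli space of $n$-pointed curves with level $\ell$ structure. Its smooth completion is $\overline V$, and $\chi=2g(\overline V)-2+\#(\overline V-V)$. We use the following known facts.

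\begin{enumerate}
\item[(a)] The field $K$ is totally real. After a real linear change of coordinates in $\C=\R^2$, all relative periods of $\omega$ lie in $K^2$, and the absolute periods span $K^2$ over $\Q$ (\cite{KS}, \cite{M1}).
\item[(b)] The $d$ Galois conjugates of the plane $\langle{\rm Re}\,\omega,{\rm Im}\,\omega\rangle\subset H^1(X,\R)$ are pairwise orthogonal subvariations of Hodge structure over $V$. The differences $z_i-z_j$ are torsion in the corresponding quotient of the Jacobian (\cite{M1}, \cite{M2}).
\item[(c)] The stable pointed curve at a cusp of $V$ arises by making all cylinders in a periodic direction infinitely long. The limit differential has simple poles at all nodes and zeroes of multiplicities $m_i$ at the marked points (\cite{Ma}).
\item[(d)] The holomorphic part $L_\sigma$ of the conjugate plane indexed by $\sigma:K\to\R$ has degree $\lambda_\sigma\chi/2$ on $\overline V$. Here $\lambda_\sigma$ is the non-negative Lyapunov exponent of this plane, and $\lambda_{\sigma_0}=1$ (\cite{M1}, \cite{BM1}).
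\end{enumerate}

Let $\Lambda\subset K^2$ be the group of relative periods, and let $\cO=\{x\in K\mid x\Lambda\subset\Lambda\}$. Denote by $\fa\subset K$ the additive group generated by the determinants $\det(v,w)$ with $v,w\in\Lambda$. It is a lattice and an $\cO$-module. By the bilinear relations it contains the area $a$ of $(X,\omega)$. We call $b\in\fa$ a {\em partial area} if
\begin{equation}\label{box}
0<\sigma(b/a)\leq1\quad\text{for all }\sigma:K\to\R.
\end{equation}
There are finitely many partial areas, and $a$ is one of them. Put
\begin{equation}\label{N}
N={\rm disc}(\cO)\prod_{b}\,[\cO_K\fa:\cO_Kb],
\end{equation}
where $b$ runs over the partial areas and $\cO_K$ is the maximal order. This integer does not depend on the coordinates. No index in \eqref{N} exceeds $[\cO_K\fa:\cO_Ka]$. If $K=\Q$, then $N=s!$, where $s$ is the degree of $X\to\C/\Lambda$.

From now on $p$ is a prime such that
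\begin{equation}\label{good}
p\nmid N,\qquad p>\max_i m_i,
\end{equation}
and $\ell$ is chosen prime to $p$. Let $k=\overline{\mathbb F}_p$, let $W$ be the ring of Witt vectors of $k$, and let $F$ be its fraction field. We fix an arbitrary isomorphism $\C\cong\overline F$. Since $p$ is unramified in $K$, every embedding $\sigma$ takes values in $F$.

By (b), the tori $(\Lambda\otimes\R)/\Lambda$ form an abelian scheme $A\to V$ of relative dimension $d$ with an action of $\cO$. The Abel map based at $z_1$ induces a morphism $\varphi$ from the universal curve to $A$, and
\begin{equation}\label{zero}
\varphi(z_i)=0,\qquad i=1,\dots,n.
\end{equation}
Indeed, by (b) the image of a path from $z_1$ to $z_i$ is a vector of $\Lambda\otimes\Q=K^2$. Its $\sigma_0$-component is the period of $\omega$ along the path, so the vector lies in $\Lambda$. The differential $\omega$ is the pullback of an invariant form on which $\cO$ acts through $\sigma_0$.

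Let $J$ be the relative Jacobian, $\rho:J\to A$ the homomorphism induced by $\varphi$, and $\mu=\rho\rho^\vee:A^\vee\to A$.

\begin{lemma}\label{mu}
The map $\mu$ is an $\cO$-linear polarization of $A^\vee$ of degree prime to $p$.
\end{lemma}

\begin{proof}
It is a polarization because $\rho$ is surjective. On homology it is given by the bivector $\varphi_*[X]\in\bigwedge^2\Lambda$. The conjugate planes are orthogonal, so for any $K$-basis $v,w$ of $K^2$
\begin{equation}\label{bivector}
\varphi_*[X]=\sum_\sigma\sigma\!\left(\frac{a}{\det(v,w)}\right)v^\sigma\wedge w^\sigma .
\end{equation}
This gives $\cO$-linearity. Since $p\nmid{\rm disc}(\cO)$, we can take for $v,w$ a basis of $\Lambda\otimes\Z_{(p)}$ over $\cO\otimes\Z_{(p)}$, and the components $v^\sigma,w^\sigma$ then form a basis of $\Lambda\otimes W$. Both $\det(v,w)$ and $a$ generate $\fa$ at $p$. Hence all coefficients in \eqref{bivector} are units.
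\end{proof}

The bivector \eqref{bivector} is essentially the $J$-invariant of Kenyon and Smillie \cite{KS}.

Choose a $\Z$-basis $x_1,\dots,x_d$ of $\cO$, and let $y_1,\dots,y_d\in\cO\otimes\Z_{(p)}$ be the dual basis for the trace form. The map $u(x)=\rho^\vee\mu^{-1}x\rho$ from $\cO$ to $\End(J)\otimes\Z_{(p)}$ is multiplicative and has self-adjoint values. Therefore
\begin{equation}\label{idem}
\eps_\sigma=\sum_j\sigma(y_j)\,u(x_j)\in\End(J)\otimes W
\end{equation}
are orthogonal self-adjoint idempotents. We write $\eps=\eps_{\sigma_0}$.

Next we describe the integral model. The normalization of $\Mb_g$ in the moduli space with level $\ell$ structure is a projective scheme over $W$ \cite{De}. Its pullback $\overline M$ to $\Mb_{g,n}$ is again projective and carries a stable pointed curve. Let $M\subset\overline M$ be the locus of smooth curves. Take a finite extension $R$ of $W$ over whose fraction field $V$, its cusps and all the above maps are defined. Let $\cV$ be the normalization of the closure of the image of $V$ in $\overline M_R$. We denote by $\cV_k$ its special fiber, by $\cV^\circ$ the preimage of $M_R$, and by $f:\cC\to\cV$ the stable pointed curve.

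Homomorphisms of semi-abelian schemes extend over a normal base (\cite{FC}, Proposition I.2.7). Thus the $\eps_\sigma$ act on the Hodge bundle $\E=f_*\omega_{\cC/\cV}$. The direct summands $L_\sigma=\eps_\sigma\E$ extend the line bundles in (d). For $L=L_{\sigma_0}$ we have the evaluation map
\begin{equation}\label{ev}
f^*L\longrightarrow\omega_{\cC/\cV}\Big(-\sum m_iz_i\Big).
\end{equation}
By (c), it is an isomorphism over $\overline V$.

\section{Reduction of a differential}

In this section we fix a point of $V$ and enlarge $R$ so that it extends to a section of $\cV$. Let $\cX$ be the minimal resolution of the corresponding stable pointed curve over $R$, and let $\omega$ be a generator of $L$ along the section. Then
\begin{equation}\label{div}
{\rm div}(\omega)=\sum m_iz_i+\Omega ,
\end{equation}
where $\Omega$ is an effective vertical divisor. Its support is not the whole special fiber, because $L$ is a subbundle of $\E$.

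Assume that the fiber of $A$ at our point has good reduction, and let $\cA$ be its smooth model. The map $\varphi$ extends to $\cX\to\cA$, since $\cX$ is regular and $\cA_k$ contains no rational curves. By Lemma \ref{mu}, $\omega=\varphi^*\alpha$, where $\alpha$ generates the $\sigma_0$-eigenline of invariant forms on $\cA$.

In characteristic $p$ a non-constant map may well kill $\alpha$. The partial areas measure when this can happen.

\begin{lemma}\label{area}
Every component of $\Omega$ is contracted by $\varphi$.
\end{lemma}

\begin{proof}
For a component $Y$ of $\cX_k$, let $\rho_Y$ be the induced homomorphism from the Jacobian of its normalization to $\cA_k$. Put
$$e_Y=\rho_Y\rho_Y^\vee\mu^{-1}\in\End(\cA_k)\otimes\Z_{(p)} .$$
This element is symmetric and positive semidefinite for the Rosati involution of $\mu^{-1}$. For a prime $q\neq p$ the Tate module of $\cA_k$ is $\Lambda\otimes\Z_q$, and $\rho_Y\rho_Y^\vee$ is given by the class $\varphi_*[Y]\in\bigwedge^2\Lambda\otimes\Z_q$. These classes add up to $\varphi_*[X]$, so $\sum_Ye_Y=1$.

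Suppose that $Y$ is not contracted, so that $e_Y\neq0$, and set
$$t=\sum_jx_j\,e_Y\,y_j\in\End(\cA_k)\otimes\Z_{(p)} .$$
Over $\R$ we have $t=\sum_\sigma1_\sigma e_Y1_\sigma$, where $1_\sigma$ are the primitive idempotents of $K\otimes\R$. Hence $t$ commutes with $K$, is symmetric, and satisfies $0\leq t\leq1$. It has the same trace as $e_Y$, so $t\neq0$.

We claim that $t\in K$. The algebra $K[t]$ consists of symmetric elements, so it is a product of totally real fields $K_r\supset K$. Let $B_r$ be the corresponding isogeny factors of $\cA_k$. The rational Tate module of $B_r$ is free over $K_r\otimes\Q_q$. Its rank is even, because $K_r$ is self-adjoint for the Weil pairing. Therefore $\dim B_r\geq[K_r:\Q]\geq d=\dim\cA_k$, which proves the claim.

Next we show that $b=ta$ is a partial area. The inequalities \eqref{box} are already proved. The determinant maps $\bigwedge^2\Lambda\otimes\Z_q$ to $\fa\otimes\Z_q$. It depends only on the coefficients of the bivectors $v^\sigma\wedge w^\sigma$. By the definition of $t$, the coefficient of $v^\sigma\wedge w^\sigma$ in $\varphi_*[Y]$ is $\sigma(t)$ times that in \eqref{bivector}. So the determinant of $\varphi_*[Y]$ is $ta$, and $b\in\fa\otimes\Z_q$ for all $q\neq p$. At $p$ the element $t$ is integral and the order $\cO$ is maximal, so $b\in\fa\otimes\Z_{(p)}$. Thus $b\in\fa$.

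Since $p\nmid N$, both $a$ and $b$ generate $\fa$ at $p$. Hence $t$ is a unit at $p$, and $t^*\alpha=\sigma_0(t)\alpha$ is non-zero on $\cA_k$. On the other hand, if $Y$ were a component of $\Omega$, then $\rho_Y^*\alpha=0$. As $\alpha$ is an eigenform of every $x_j$, this would give $t^*\alpha=0$.
\end{proof}

\begin{lemma}\label{ghost}
We have $\Omega=0$. Without the assumption on the reduction of $A$, the same holds provided that no $z_i$ meets $\Omega$.
\end{lemma}

\begin{proof}
Let $Y=\bigcup Y_v$ be a connected component of the support of $\Omega$, and let $\Omega_Y$ be the part of $\Omega$ supported on $Y$. The intersection form on $Y$ is negative definite. In particular, a $\Q$-divisor $E$ on $Y$ with $E\cdot Y_v\leq0$ for all $v$ is effective. Define a $\Q$-divisor $G$ on $Y$ by
$$\Big(G+\sum(m_i+1)z_i\Big)\cdot Y_v=0\quad\text{for all }v.$$
By \eqref{div},
\begin{equation}\label{adj}
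(\Omega_Y-G)\cdot Y_v=\deg\omega_{\cX/R}(Z)|_{Y_v}\geq0 ,
\end{equation}
so $\Omega_Y\leq G$. If $Y$ carries no marked point, then $G=0$, which is a contradiction. This proves the second statement.

Suppose that $Y$ carries a marked point. Then \eqref{adj} is strict for some $v$, so $\Omega_Y\neq G$. We get a contradiction by showing that $\Omega_Y\geq G$.

By Lemma \ref{area} and \eqref{zero}, $\varphi(Y)$ is the origin of $\cA_k$. Let $\xi_1,\dots,\xi_d$ be local equations of the zero section of $\cA$ at this point. The form $\alpha$ is closed, and its Taylor terms of degree less than $p-1$ can be integrated over $R$. Hence
\begin{equation}\label{taylor}
\alpha=dP+\sum_{|I|=p-1}\sum_jc_{I,j}\,\xi^I\,d\xi_j ,
\end{equation}
where $P\in R[\xi_1,\dots,\xi_d]$ has no constant term and the $c_{I,j}$ are regular. Pull this back to a neighborhood of $Y$, omitting the terms that vanish identically.

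Let $z_i$ be a section that meets $Y$. By \eqref{zero} all functions $\varphi^*\xi_j$ vanish along $z_i$. So $\varphi^*(\xi^I\xi_j)$ vanishes there to order at least $p\geq m_i+1$. The pullback of the double sum in \eqref{taylor} vanishes to order at least $p-1\geq m_i$, and $\omega$ vanishes to order $m_i$. As the generic fiber has characteristic zero, $\varphi^*P$ also vanishes along $z_i$ to order at least $m_i+1$.

Let $h$ be one of the functions $\varphi^*P$, $\varphi^*(\xi^I\xi_j)$, and let $H$ be the part of ${\rm div}(h)$ supported on $Y$. Since $h$ is regular near $Y$,
$$0={\rm div}(h)\cdot Y_v\geq\Big(H+\sum(m_i+1)z_i\Big)\cdot Y_v=(H-G)\cdot Y_v ,$$
whence $H\geq G$. The special fiber is reduced, so the relative logarithmic differential of any non-zero rational function is regular at the generic point of $Y_v$. Thus at this point every term of \eqref{taylor} pulls back to one of the functions $h$ times a regular form. This gives $\Omega_Y\geq G$.
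\end{proof}

\section{Reduction of the Teichm\"uller curve}

The points where $A$ degenerates require no further restriction on $p$. They are controlled by positivity. Recall that in any characteristic the cotangent classes $\psi_i$ are nef on $\Mb_{g,n}$, and the class $\kappa=f_*\big(c_1(\omega_f(Z))^2\big)$ is ample (\cite{Ko}, \cite{Co}, \cite{Ke}).

\begin{lemma}\label{all}
The map \eqref{ev} is an isomorphism, and every irreducible component of $\cV_k$ meets $\cV^\circ$.
\end{lemma}

\begin{proof}
Restricting \eqref{ev} to $z_i$, we obtain an effective Cartier divisor $D_i$ on $\cV$ of class $(m_i+1)\psi_i-c_1(L)$. It is vertical by (c).

Call a component $B$ of $\cV_k$ {\em polar} if $L$ has a non-zero residue at some node of the curve over the generic point of $B$. On a finite cover of $B$ this residue is a non-zero map from $L$ to the trivial bundle. So
\begin{equation}\label{polar}
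\deg L|_B\leq0\quad\text{for polar }B.
\end{equation}

Let $B$ be non-polar. Take a general closed point $x\in B$ and a point of $V$ specializing to $x$. Let $\Xi$ be the character group of the toric part of ${\rm Pic}^0(\cC_x)$. The residues give a surjection $\E_x\to\Xi\otimes k$ that commutes with endomorphisms. Hence $\eps(\Xi\otimes k)=0$. The module $u(1)(\Xi\otimes\Z_{(p)})$ is torsion free, and therefore free, over $\cO\otimes\Z_{(p)}$. Its rank is $\dim\eps(\Xi\otimes k)$, so it vanishes. This means that $A$ has good reduction at the chosen point. By Lemma \ref{ghost}, $x\notin D_i$.

Thus all components $B$ of $D_i$ are polar, and $D_i\cdot B\geq0$ by \eqref{polar}. It follows that $D_i^2\geq0$. By Zariski's lemma, $D_i$ is a rational multiple of the connected fiber $\cV_k$. But $\deg L=\chi/2>0$, so some component of $\cV_k$ is non-polar. Hence $D_i=0$ for all $i$. Every closed point of $\cV_k$ is a specialization of a point of $V$, and the second part of Lemma \ref{ghost} now shows that \eqref{ev} is an isomorphism.

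Suppose that the general curve over a component $B$ is singular. By what we have just proved, $B$ is polar and $\deg L|_B=(m_i+1)\deg\psi_i|_B\geq0$. So all these degrees vanish. Squaring the class of $\omega_f(Z)=f^*L\big(\sum(m_i+1)z_i\big)$ gives $\kappa\cdot B=0$. This is impossible, because $\cV$ is finite over $\Mb_{g,n}$.
\end{proof}

To see that $\cV^\circ$ is smooth we need the infinitesimal form of period coordinates. The usual argument (cf.\ \cite{M3}) works in characteristic $p$. For a systematic study of strata in positive characteristic see \cite{GHM}.

\begin{lemma}\label{per}
Let $C$ be a smooth curve over an algebraically closed field of characteristic $0$ or $p$, and let ${\rm div}(\omega)=\sum m_iz_i$. Consider a first order deformation of $(C,Z,\omega)$ that preserves the multiplicities. If the class of $\omega$ in $H^1_{dR}(C,Z)$ is horizontal for the Gauss--Manin connection $\nabla$, then the deformation is trivial.
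\end{lemma}

\begin{proof}
Such deformations are classified by the first hypercohomology of the complex $T_C(-Z)\to\Omega^1_C(-\sum m_iz_i)$, whose differential is the Lie derivative of $\omega$. Contraction with $\omega$ identifies it with the subcomplex
$$\cO_C\Big(-\sum(m_i+1)z_i\Big)\xrightarrow{\ d\ }\Omega^1_C\Big(-\sum m_iz_i\Big)$$
of the relative de Rham complex $\cO_C(-Z)\to\Omega^1_C$. By Cartan's formula, the induced map sends a deformation to $\nabla[\omega]$, up to sign. The quotient complex is spanned at $z_i$ by $\zeta^j\mapsto j\zeta^{j-1}d\zeta$ for $1\leq j\leq m_i$, where $\zeta$ is a local parameter. It is acyclic since $p>m_i$. So the induced map is an isomorphism.
\end{proof}

The logarithmic cotangent bundle of $\Mb_{g,n}$ is $f_*(\omega_f^2(Z))$. Therefore the square of a local section $\omega$ of $L$ defines a 1-form $\theta(\omega^2)$ on the base with at most logarithmic poles along the boundary. Over smooth curves $\theta(\omega^2)=\pm\langle\nabla\omega,\omega\rangle$.

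\begin{lemma}\label{smooth}
The scheme $\cV^\circ$ is smooth over $R$, and $\theta:L^2\to\Omega^1_{\cV^\circ/R}$ is an isomorphism. Moreover, $\cV^\circ\to M_R$ and $L$ are defined over $W$.
\end{lemma}

\begin{proof}
The $d$-tuples $(u_1,\dots,u_d)$ of endomorphisms of the Jacobian are parametrized by a separated unramified scheme over $M$. Put $\nu=\deg\mu$, and on this scheme set $\eps=\nu^{-1}\sum\sigma_0(y_j)u_j$. Let $\cS$ be the closed subscheme defined by three conditions:
\begin{itemize}
\item every $u_j$ kills the classes $z_i-z_1$;
\item $\eps$ acts as a self-adjoint idempotent on $H^1_{dR}$, with rank 2 on $H^1_{dR}$ and rank 1 on $\E$;
\item the forms in $\eps\E$ vanish on $\sum m_iz_i$.
\end{itemize}
The endomorphisms $\nu u(x_j)$ define a map $\cV^\circ\to\cS_R$. It is finite and birational onto its image, since this is true of $\cV^\circ\to M_R$.

Consider a tangent vector to a geometric fiber of $\cS$ on which $\theta$ vanishes. Let $\omega$ generate $\eps\E$ over the dual numbers, and let $\omega_J$ be the corresponding form on the Jacobian. Endomorphisms are horizontal, so $\nabla\omega_J$ lies in the symplectic plane $\eps H^1_{dR}$. It is orthogonal to $\omega_J$, hence proportional to it. After rescaling we have $\nabla\omega_J=0$ in $H^1_{dR}(J)=H^1_{dR}(J,0)$.

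Let $\iota$ be the Abel map based at $z_1$. Each $u_j\iota$ is a map of pairs $(C,Z)\to(J,0)$, and
$$\omega=\nu^{-1}\sum_j\sigma_0(y_j)\,(u_j\iota)^*\omega_J .$$
So $\omega$ is horizontal in $H^1_{dR}(C,Z)$. By Lemma \ref{per} the pointed curve does not move. Since $\cS\to M$ is unramified, the tangent vector is zero.

Thus the fibers of $\cS$ have tangent spaces of dimension at most 1, on which $\theta$ is injective. At a closed point of the special fiber, the completed local ring of $\cS_R$ is then a quotient of $R[[T]]$. If the point is in the image of $\cV^\circ$, this ring has dimension at least 2, so it equals $R[[T]]$. The same reasoning applies on the generic fiber. Therefore $\cS_R$ is smooth along the image, and $\cV^\circ$ maps isomorphically onto a connected component of $\cS_R$.

The image of this component in $\cS$ is a connected component $\cS_0$ that is smooth over $W$. Its special fiber is non-empty by Lemma \ref{all}, so it has a $W$-point by Hensel's lemma. Its generic fiber is therefore geometrically connected, and $\cV^\circ=(\cS_0)_R$.
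\end{proof}

We can now state and prove the main result.

\begin{theorem}\label{main}
Let $(X,\omega)$ be any Veech surface of genus $g\geq2$, and let $N$ be given by \eqref{N}. Let $p$ be a prime with $p\nmid N$ and $p>\max m_i$. Then for any isomorphism $\C\cong\overline F$ and any level $\ell\geq3$ prime to $p$, the family $\cC\to\cV$ is defined over $W$, and:
\begin{enumerate}
\item[(i)] $\cV$ is smooth and projective, and the cusps extend to disjoint sections whose union $\partial$ is exactly the locus of singular fibers;
\item[(ii)] $\omega_{\cC/\cV}\cong f^*L\big(\sum m_iz_i\big)$ by means of the tautological differential;
\item[(iii)] $\theta:L^2\to\Omega^1_{\cV/W}(\log\partial)$ is an isomorphism.
\end{enumerate}
\end{theorem}

\begin{proof}
We first work over $R$. Part (ii) is contained in Lemma \ref{all}. By Lemmas \ref{all} and \ref{smooth} the curve $\cV_k$ is generically smooth. It is reduced, because $\cV$ is normal.

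Consider the finitely many points $x\in\cV_k-\cV^\circ$. Denote by $r_x$ the number of branches of $\cV_k$ at $x$, by $\delta_x$ its delta invariant, and by $c_x$ the number of cusps specializing to $x$. The locus of singular fibers is the support of a Cartier divisor without vertical components, so $c_x\geq1$. We also have $\delta_x\geq r_x-1$.

Let $\widetilde V$ be the normalization of $\cV_k$. The form $\theta$ is non-zero on every component of $\widetilde V$, and has at most simple poles over the points $x$. Hence
\begin{equation}\label{count1}
\chi=2\deg L\leq\deg\Omega^1_{\widetilde V}+\sum_xr_x .
\end{equation}
On the other hand, the constancy of the arithmetic genus gives
\begin{equation}\label{count2}
\chi=\deg\Omega^1_{\widetilde V}+\sum_x(2\delta_x+c_x).
\end{equation}
Therefore
$$0\geq\sum_x(2\delta_x+c_x-r_x)\geq\sum_x(\delta_x+c_x-1).$$
It follows that $\delta_x=0$ and $c_x=1$ for all $x$, which is (i). Equality then holds in \eqref{count1}, which gives (iii).

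Finally, let $\cV_0$ be the normalization of the closure of the image of $\cS_0$ in $\overline M$. Its special fiber is generically smooth, so $(\cV_0)_R$ is normal by Serre's criterion and coincides with $\cV$. Properties (i)--(iii) descend to $\cV_0$.
\end{proof}

The level structure and the labeling of the zeroes can be removed.

\begin{corollary}\label{coarse}
Under the assumptions of Theorem \ref{main}, the completed Teichm\"uller curve $\overline{{\mathbb H}/SL(X,\omega)}$ has a smooth projective model over $W$ with disjoint cusps. The field of definition of its image in ${\mathcal M}_g$ is unramified at $p$.
\end{corollary}

\begin{proof}
This curve is the quotient of $\overline V$ by a finite group that acts on $\cV_0$. The quotient of a smooth relative curve by a finite group is smooth (\cite{KaM}, Notes on Chapters 8 and 10), and different orbits of cusps stay disjoint. The image in ${\mathcal M}_g$ is defined over $F$ for every isomorphism $\C\cong\overline F$, which gives the last statement.
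\end{proof}

\begin{corollary}\label{WD}
Let $D$ be a non-square discriminant. The conclusions of Theorem \ref{main} and Corollary \ref{coarse} hold for every component of $W_D$ at every odd prime that does not divide \eqref{ND}. Conversely, let an odd prime divide one of the factors $(D-e^2)/4$. Then for some component of $W_D$ and some isomorphism $\C\cong\overline F$, no model has property {\rm(ii)}.
\end{corollary}

\begin{proof}
By \cite{Mc1}, the components of $W_D$ are generated by the surfaces glued from two horizontal cylinders of circumferences $\gamma$ and $w$, with
$$\Lambda=\gamma\Z^2+\Z(w,0)+\Z(t,h),\qquad\gamma=\frac{e+\sqrt D}{2}.$$
Here the integers $w,h>0$, $t$ and $e$ satisfy
$$D=e^2+4wh,\qquad h+e<w,\qquad\gcd(t,w,h,e)=1,$$
and $\cO=\Z[\gamma]$ has discriminant $D$. From $wh=\gamma(\gamma-e)$ we get $\fa=\gamma\cO$ and $a=\gamma^2+wh=\gamma\sqrt D$.

For $b=\gamma(x+y\sqrt D)/2\in\fa$, condition \eqref{box} reads $0<y\pm x/\sqrt D\leq2$. So either $b=a$, or $y=1$ and $x^2<D$. The indices in \eqref{N} are $D$ and $(D-x^2)/4$. This proves the first statement.

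For the converse, we may assume that $e\leq0$. Take $t=0$, $h=1$ and $w=(D-e^2)/4$. Property (ii) implies that all residues of a generator of $L$ at a cusp are units. At the horizontal cusp their ratio is $\pm\gamma/w$. Its norm is $-1/w$, so it is not a unit at some place over the given prime.
\end{proof}

\begin{remark}
A power of the tau function of \cite{KZ} is a nowhere vanishing algebraic section over $V$ of a line bundle of the form $(\det\E)^{r}\otimes L^{-s}$. By Theorem \ref{main} the fiber $\cV_k$ is reduced and irreducible. So, after multiplication by a constant, this section trivializes the bundle on all of $\cV^\circ$. In this sense the tau function is a $p$-adic unit on the Teichm\"uller curve, as the modular discriminant is in genus one.
\end{remark}

\section{Individual Lyapunov exponents}

The classical formula of Deuring and Eichler counts supersingular elliptic curves, that is, those whose holomorphic differential is exact. For abelian varieties with real multiplication, the role of the Hasse invariant is played by the partial Hasse invariants of Goren \cite{Go}. Their restrictions to Teichm\"uller curves of good reduction were related to Picard--Fuchs equations in \cite{BL}; see also \cite{BM2}. Theorem \ref{main} gives an exact count on any Teichm\"uller curve at all primes \eqref{good}. The simplicity of the zeroes below is proved by Igusa's argument \cite{Ig}.

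Let ${\rm Fr}$ be the Frobenius automorphism of $F$, and put $\sigma_p={\rm Fr}^{-1}\circ\sigma_0$. Through $\C\cong\overline F$ this is again a real embedding of $K$.

\begin{theorem}\label{lyap}
Under the assumptions of Theorem \ref{main}, the number of points of $\cV^\circ(k)$ at which $\omega$ is the differential of a rational function is
\begin{equation}\label{mass}
\frac{\chi}{2}\,\big(p\,\lambda_{\sigma_p}-1\big).
\end{equation}
\end{theorem}

\begin{proof}
The Verschiebung of the semi-abelian scheme ${\rm Pic}^0$ over $\cV_k$ induces a map from $\E$ to its Frobenius pullback $\E^{(p)}$ that commutes with endomorphisms. Since $\eps\E^{(p)}=L_{\sigma_p}^{\,p}$, we get a map
$$h:L\longrightarrow L_{\sigma_p}^{\,p}.$$
Over a smooth curve $h$ is the linearization of the Cartier operator, so it vanishes exactly when $\omega$ is exact. At a cusp $\omega$ has non-zero residues by Theorem \ref{main}(ii), so it restricts non-trivially to the toric part of ${\rm Pic}^0$. The Verschiebung of a torus is an isomorphism, and therefore $h$ does not vanish at the cusps. By (d), the degree of ${\rm div}(h)$ is given by \eqref{mass}.

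It remains to check that the zeroes are simple. Over $\cV_k^\circ$ the Verschiebung maps $\cH=H^1_{dR}(J)$ horizontally onto $\E^{(p)}$. Let $\cN$ be its kernel on the rank 2 bundle $\eps\cH$. This is a horizontal line subbundle, and $h$ is the projection $L\to\eps\cH/\cN$. At a zero of $h$ we have $L=\cN$, and the derivative of $h(\omega)$ is $\nabla\omega$ modulo $L$. It is non-zero by Theorem \ref{main}(iii).
\end{proof}

By the Chebotarev density theorem, every embedding of $K$ occurs as $\sigma_p$ for infinitely many primes $p$ and suitable isomorphisms $\C\cong\overline F$. So each of the exponents $\lambda_\sigma$ is determined by a single count. When $d=g$, this gives the whole Lyapunov spectrum.

\begin{corollary}
If $p=\max m_i+1$ is a prime that does not divide $N$, then $\lambda_{\sigma_p}=1/p$.
\end{corollary}

\begin{proof}
An exact differential in characteristic $p$ cannot have a zero of multiplicity $p-1$. So the number \eqref{mass} is zero.
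\end{proof}

For $D\equiv2\bmod3$ the prime $3$ does not divide \eqref{ND}, and we recover the value $1/3$ of the second exponent of $W_D$ found by Bainbridge \cite{Ba}.

\begin{remark}
The curve $W_5$ is the orbifold of signature $(2,5,\infty)$, with $\chi=3/10$. For the inert prime $p=7$, formula \eqref{mass} gives the orbifold count $1/5$. It is accounted for by the point of order 5, which is $y^2=x^5+1$ with $\omega=dx/y$. Indeed, $\omega=y^{-7}(x^5+1)^3dx$ is exact in characteristic 7, because $(x^5+1)^3$ contains neither $x^6$ nor $x^{13}$.
\end{remark}

\end{document}
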